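\documentclass[oneside,12pt]{amsart}
\usepackage{amssymb,amsmath}

\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\X{{\mathcal X}}
\def\A{{\mathcal A}}
\def\B{{\mathcal B}}
\def\CC{{\mathcal C}}
\def\DD{{\mathcal D}}
\def\G{{\mathcal G}}
\def\M{{\mathcal M}}
\def\N{{\mathcal N}}
\def\cO{{\mathcal O}}
\def\fY{{\mathfrak Y}}
\def\fZ{{\mathfrak Z}}
\def\fU{{\mathfrak U}}
\def\fu{{\mathfrak u}}
\def\m{{\mathfrak m}}
\def\sHom{{\mathcal H}om}
\def\sEnd{{\mathcal E}nd}
\def\lt{\otimes^{L}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\rk}{rank}

\newtheorem{Th}{Theorem}[section]
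\newtheorem{cor}[Th]{Corollary}
\newtheorem{lem}[Th]{Lemma}
\newtheorem{prop}[Th]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[Th]{Definition}
\newtheorem{example}[Th]{Example}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Discrete Torsion and Desingularizations]{Discrete Torsion and Desingularizations of Calabi--Yau Orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
In this paper we show that the twisted orbifold cohomology of a
three--dimensional Calabi--Yau orbifold is the cohomology of a partial
desingularization, as proposed by Vafa and Witten. For every flat gerbe
$\alpha$ on such an orbifold $\X$ we construct a projective Calabi--Yau
threefold, obtained from the variety underlying $\X$ by a deformation and
a crepant partial resolution, whose intersection cohomology has the same
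Hodge numbers as $H^*_{orb}(\X,\alpha)$.
\end{abstract}

\maketitle

\section{Introduction}

The stringy invariants of an orbifold are meant to describe the spaces
obtained by removing its singularities. For crepant resolutions this
expectation has been borne out. The orbifold Hodge numbers of a Gorenstein
orbifold agree with the Hodge numbers of any crepant resolution \cite{Y},
and in dimension three Bridgeland, King and Reid \cite{BKR} construct such
a resolution together with an equivalence of derived categories.

These invariants can also be twisted, by discrete torsion \cite{V} or more
generally by a flat gerbe $\alpha\in H^2(B\X,U(1))$. The inverse
transgression of $\alpha$ is a flat line bundle on the inertia orbifold,
and cohomology with coefficients in it is the twisted orbifold cohomology
$H^*_{orb}(\X,\alpha)$ of \cite{R1}, \cite{PRY}. This is the target of
the Chern character for twisted orbifold $K$--theory \cite{AR},
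\cite{TX}.

The geometric meaning of the twisted groups has been much less clear. Vafa
and Witten \cite{VW} proposed that they describe a space reached by
\emph{deforming} the singularities as well as resolving them, and that
some singularities survive this process. Their main example is
$T^6/(\Z/2)^2$. Discrete torsion changes its Hodge numbers
$(h^{1,1},h^{2,1})$ from $(51,3)$ to $(3,51)$. The $51$ twisted moduli
deform the orbifold to a threefold with $64$ nodes, and the twisted Hodge
numbers are those of a non--K\"ahler small resolution of this threefold.
Smoothing the nodes gives the different answer $(3,115)$.

Ruan \cite[\S 6.2]{R2} records as an open problem the identification of
the desingularization that belongs to a given discrete torsion. Adem, Ruan
and Zhang \cite{ARZ} recall that describing desingularizations was among
the reasons for introducing the twisted theory. As far as we know, the
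proposal has been verified only in examples. We prove it in dimension
three, for all isotropy groups and all flat gerbes. Since the surviving
singularities need not have a small resolution, we use intersection
cohomology, which is the cohomology of a small resolution whenever one
exists.

\begin{Th}\label{main}
Let $\X$ be a three--dimensional Calabi--Yau orbifold with underlying
variety $X$, and let $\alpha\in H^2(B\X,U(1))$. There are flat projective
families $X_t$ and $Y_t$ of Calabi--Yau threefolds with canonical
singularities over a smooth pointed curve, with $X_0=X$, and a family of
crepant birational morphisms $Y_t\to X_t$, such that for $t\neq 0$ the
variety $Y_t$ is $\Q$--factorial and
$$IH^{p,q}(Y_t)\cong H^{p,q}_{orb}(\X,\alpha)\qquad\text{for all }p,q.$$
\end{Th}

The starting point is that $\alpha$--twisted sheaves on $\X$ are modules
over a sheaf of noncommutative algebras with centre $\cO_X$. Our first
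ingredient is a twisted McKay correspondence (Theorem \ref{mckay}). It
produces a partial resolution $Y_0\to X$, carrying a derived equivalent
algebra, on which all the twisted classes of type $(1,1)$ have become line
bundles. As in \cite{BKR} and \cite{VdB}, $Y_0$ is a moduli space of
point--like modules. Those arguments need every semistable module to be
stable, which fails in the presence of a gerbe, and we replace them by an
argument with local cohomology.

Our second ingredient is deformation theory. The twisted classes of type
$(2,1)$ deform the algebra, and we show that its centre deforms with it.
The resulting family of threefolds has $h^{2,1}$ effective parameters,
which bounds the intersection cohomology of its generic fibre from below.
The opposite bound comes from Hochschild homology, once the deformed
category has been algebraized.

The idea of deforming a twisted group algebra and reading off the geometry
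from its centre is due to Douglas and Fiol \cite{DF} and to Berenstein and
Leigh \cite{BL}. It was carried out for $\C^3/(\Z/2)^2$ by
C\u{a}ld\u{a}raru, Giaquinto and Witherspoon \cite{CGW}. The surviving
singularities were studied by Aspinwall and Morrison \cite{AM}, and the
geometry attached to general flat gerbes on $T^6/(\Z/2)^2$ has recently
been examined by Boyle Smith and Tachikawa \cite{BT}.

Theorem \ref{main} passes from a twisting to a geometry. The converse is
false, since Joyce's desingularizations of $T^6/\Z_4$ \cite{J} are not all
accounted for by gerbes \cite{AP}. It is suggested in \cite{ARZ} that
classes in $H^4(B\X,\Z)$ account for these, and we do not address that
question. Nor do we classify the singularities of $Y_t$.

A comment on notation: varieties are complex unless another field is
named, modules are left modules, and derived categories carry their dg
enhancements. Hochschild homology is indexed so that $H^q(\Omega^p)$
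contributes to $HH_{p-q}$.

\section{Preliminaries on Gerbes and Orders}

\begin{dfn}
A \emph{Calabi--Yau threefold} is a normal projective threefold $Y$ with
canonical singularities such that $\omega_Y\cong\cO_Y$ and
$H^1(Y,\cO_Y)=0$. A \emph{Calabi--Yau orbifold} is a smooth connected
Deligne--Mumford stack $\X$ of dimension three, with trivial generic
isotropy, trivial canonical bundle and projective coarse space $X$, such
that $H^1(X,\cO_X)=0$.
\end{dfn}

The singularities of a Calabi--Yau threefold are rational and Gorenstein,
and they are Du Val in codimension two \cite{KM}. By duality
$H^2(Y,\cO_Y)=0$. The coarse space of a Calabi--Yau orbifold is a
Calabi--Yau threefold, and the locus with nontrivial isotropy has
dimension at most one.

\begin{lem}\label{IH}
Let $Y$ be a Calabi--Yau threefold and $U\subset Y$ a smooth open set
whose complement has dimension at most one. Let $\tilde Y\to Y$ be a
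resolution which is an isomorphism over $U$, such that
$D=\tilde Y\setminus U$ is a simple normal crossing divisor.
\begin{enumerate}
\item[(a)] $IH^2(Y)=H^2(U)=\Cl(Y)\otimes\C$, and
$H^2(\tilde Y)\to H^2(U)$ is onto.
\item[(b)] $IH^3(Y)$ is the image of $H^3_c(U)\to H^3(U)$, and
$\dim IH^{2,1}(Y)$ is the rank of
$$H^1(\tilde Y,\Omega^2(\log D)(-D))\longrightarrow
H^1(\tilde Y,\Omega^2(\log D)).$$
\end{enumerate}
\end{lem}

\begin{proof}
Let $j:U\to Y$ be the inclusion. Along a general point of a curve in
$Y\setminus U$ the link is a rational homology sphere. By Deligne's
construction, the cone of the map from the unshifted intersection complex
to $Rj_*\C$ therefore lies in degrees $\geq 3$. So $IH^k(Y)\to H^k(U)$ is
bijective for $k\leq 2$ and injective for $k=3$. Dually,
$H^3_c(U)\to IH^3(Y)$ is onto.

By the decomposition theorem the map $IH^*(Y)\to H^*(U)$ factors through
$H^*(\tilde Y)$. Hence $H^2(U)$ is the quotient of
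$H^2(\tilde Y)=\Pic(\tilde Y)\otimes\C$ by the components of $D$. The two
groups displayed in (b) are $Gr^2_F$ of $H^3_c(U)$ and of $H^3(U)$, and
morphisms of mixed Hodge structures are strict.
\end{proof}

Now let $\X$ be a Calabi--Yau orbifold and $\alpha\in H^2(B\X,U(1))$. The
inverse transgression of $\alpha$ (see \cite[\S 4]{ARZ}) lies in
$H^1(B\wedge\X,U(1))$. It defines a flat line bundle $L_\alpha$ on the
inertia orbifold $\wedge\X$, trivial on the untwisted sector.

\begin{dfn}
The twisted orbifold cohomology is
$$H^{p,q}_{orb}(\X,\alpha)=\bigoplus_{(g)}
H^{p-\iota(g),\,q-\iota(g)}(\X_{(g)},L_\alpha),$$
where $\X_{(g)}$ runs over the components of $\wedge\X$ and $\iota(g)$ is
the age. We write $h^{p,q}$ for its dimension.
\end{dfn}

The twisted sectors are curves of age one and points of age one or two.
Duality and the involution $g\mapsto g^{-1}$ give $h^{1,1}=h^{2,2}$ and
$h^{2,1}=h^{1,2}$. The only other nonzero numbers are
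$h^{0,0}=h^{3,0}=h^{0,3}=h^{3,3}=1$. The intersection cohomology of a
Calabi--Yau threefold has a Hodge diamond of the same shape, so in Theorem
\ref{main} only $h^{1,1}$ and $h^{2,1}$ have to be compared.

Classes coming from $H^2(B\X,\R)=H^2(X,\R)$ have trivial inverse
transgression, and they form a divisible subgroup of finite index. We may
therefore assume that $\alpha$ has finite order $n$. It is then
represented by an algebraic $\mu_n$--gerbe $\G\to\X$, and an
$\alpha$--twisted sheaf is a sheaf of weight one on $\G$.

\begin{dfn}
A \emph{crepant order} on a Calabi--Yau threefold $Y$ is a coherent sheaf
of $\cO_Y$--algebras $\A$ which is maximal Cohen--Macaulay, is Azumaya
outside a closed set of dimension at most one, and has stalks of finite
global dimension.
\end{dfn}

This is a twisted form of the noncommutative crepant resolutions of
\cite{VdB}. Every coherent $\A$--module has a finite resolution by locally
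projective ones, and the derived category $D^b(\A)$ is smooth and proper.
The reduced trace form identifies $\A$ with $\sHom(\A,\omega_Y)$, since it
does so in codimension one. Thus $D^b(\A)$ is Calabi--Yau of dimension
three, and in particular
$$\Ext^i(M,M')\cong\Ext^{3-i}(M',M)^*,\qquad HH^k(\A)\cong HH_{3-k}(\A).$$
If $A$ is the ring of sections of $\A$ over an affine open set and $S$ is
a finite--dimensional $A$--module, then
\begin{equation}\label{locdual}
\RHom_A(S,A)\cong S^*[-3].
\end{equation}
Let $N(\A)$ be the quotient of $K_0(\A)\otimes\Q$ by the radical of the
Euler form $\chi$. The simple modules at the Azumaya points all have the
same class $\delta\in N(\A)$. We have $\chi(\delta,M)=0$ whenever the
support of $M$ is not all of $Y$.

\begin{lem}\label{easy}
Let $O\supset\Q$ be a normal noetherian domain and $B$ a finite
$O$--algebra which is reflexive and Azumaya in codimension one.
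\begin{enumerate}
\item[(a)] Every $O$--linear derivation of $B$ is inner.
\item[(b)] Modulo modules supported in codimension $\geq 2$, the rational
Grothendieck group of finite $B$--modules is spanned by $[B]$ and the
classes $[B\otimes\cO_D]$ of prime divisors $D$. The class of a principal
divisor is zero.
\end{enumerate}
Part (b) also holds for a sheaf of such algebras on a normal variety.
\end{lem}

\begin{proof}
On the Azumaya locus a derivation is the commutator with a unique element
of trace zero, and this element extends by reflexivity. For (b), there is
exactly one simple module at each point of codimension at most one. The
relation for the divisor of $\varphi$ comes from comparing the isomorphic
lattices $B$ and $\varphi B$.
\end{proof}

\begin{prop}\label{order}
There is a crepant order $\A$ on $X$ whose coherent modules are the
$\alpha$--twisted coherent sheaves on $\X$. It satisfies $HH^1(\A)=0$ and
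$$\dim HH^2(\A)=\dim HH_1(\A)=h^{2,1},\qquad
\dim HH_0(\A)=\dim N(\A)=2+2h^{1,1}.$$
\end{prop}

\begin{proof}
The stack $\G$ is smooth with projective coarse space, so it has a
generating vector bundle \cite{Kr}. Let $P$ be the part of weight one, and
let $\A$ be the direct image of $\sEnd(P)^{op}$ on $X$. \'Etale locally
$\X=[V/G]$, and $\A$ is Morita equivalent to a twisted group algebra
$\cO_V\rtimes_\alpha G$. This gives the first assertion.

We have $HH_i(\G)=\bigoplus_{p-q=i}H^q(\wedge\G,\Omega^p)$ by \cite{Ba},
\cite{HLP}. By To\"en's Riemann--Roch theorem \cite{T1}, the Chern
character identifies $K_0(\G)\otimes\C$ with the complex Chow group of
$\wedge\G$, and it takes $\chi$ to the Poincar\'e pairing modified by
invertible classes. The coarse space of each component of $\wedge\G$ is a
point, a curve or $X$, so all the even cohomology is algebraic. Hence the
numerical Grothendieck group of $\G$, tensored with $\C$, is
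$H^{even}(\wedge\G)$.

The decomposition by weights corresponds to the eigenspaces of $\mu_n$
acting on $\wedge\G$ by translation. The weight one part is the cohomology
of $\wedge\X$ with coefficients in $L_\alpha^{\pm1}$. The sign does not
affect the dimensions, and the formulas follow.
\end{proof}

\section{A Twisted McKay Correspondence}

The goal of this section is the following result.

\begin{Th}\label{mckay}
Let $\A$ be a crepant order on a Calabi--Yau threefold $X$. There is a
crepant birational morphism $\pi:Y\to X$ from a Calabi--Yau threefold, and
a crepant order $\B$ on $Y$, such that
\begin{enumerate}
\item[(a)] $D^b(\B)$ is equivalent to $D^b(\A)$;
\item[(b)] the class of every simple $\B$--module lies in $\Q\delta$;
\item[(c)] $\dim N(\A)\leq 2+2\rk\Pic(Y)$.
\end{enumerate}
\end{Th}

We begin with the construction. Let $r_0$ be the degree of $\A$, that is,
the dimension of its general simple module. Modules of dimension at most
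$r_0$ are quotients of $\A^{r_0}$, so they have only finitely many classes
in $N(\A)$. Choose locally projective modules $P^+,P^-$ such that
$$\theta(M)=\chi(P^+,M)-\chi(P^-,M)$$
vanishes on $\delta$ and on none of these classes outside $\Q\delta$.

Replace $\A$ by the Morita equivalent order
$\sEnd(\A\oplus P^+\oplus P^-)^{op}$, of degree $r$, say. We now have
orthogonal idempotents with $1=e^0+e^++e^-$, and
$\theta(M)=\dim e^+M-\dim e^-M$ for $M$ of finite length. Moreover
\begin{equation}\label{generic}
\dim e^0M\leq r_0\ \text{ and }\ \theta(M)=0\quad\Longrightarrow\quad
[M]\in\Q\delta.
\end{equation}
Stability will mean $\theta$--stability in the sense of King \cite{Ki}.

Let $\mathcal R$ be the affine $X$--scheme of algebra homomorphisms
$\A\to\Mat_r$ which send the three idempotents to the standard block
idempotents, with the ranks they have on the general simple module. The
block diagonal group $H$ acts on $\mathcal R$, with one orbit over each
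point of the Azumaya locus $X^\circ$. Let $\mathcal R'$ be the
normalization of the closure of $\mathcal R|_{X^\circ}$, and let
$p:\mathcal R'^{ss}\to Y$ be the GIT quotient for $\theta$.

Invariant functions on $\mathcal R'$ descend to $X^\circ$ and hence to
$X$. So $Y$ is normal, and $\pi:Y\to X$ is projective and an isomorphism
over $X^\circ$. Also $Y$ is finite over King's moduli space
$\mathcal R^{ss}/\!/H$. Define
$$\B=\big(p_*\Mat_r(\cO_{\mathcal R'^{ss}})\big)^H.$$
This is a coherent torsion--free sheaf of algebras. It receives a
homomorphism from $\pi^*\A$ which is an isomorphism over $X^\circ$.

\begin{lem}\label{simples}
For a closed point $y\in Y$, the simple $\B_y$--modules restrict to
pairwise nonisomorphic stable $\A$--modules, with classes in $\Q\delta$.
Let $\Sigma_y$ be the set of these modules. Only finitely many points give
the same set.
\end{lem}

\begin{proof}
A point $u$ of the closed orbit in $p^{-1}(y)$ defines a polystable module
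$N_y=\bigoplus S_i^{m_i}$. The stabilizer of $u$ has finite index in the
connected group $\Aut(N_y)=\prod GL_{m_i}$, so it equals this group. Since
$H$ is reductive, evaluation at $u$ is a surjection
$$\B_y\longrightarrow\End_\C(N_y)^{\Aut(N_y)}=\prod\End_\C(S_i).$$
An element of the kernel has characteristic polynomial $t^r$ modulo
$\m_y$, so it is nilpotent modulo $\m_y\B_y$ by Cayley--Hamilton. Hence
the kernel is the radical, and the $S_i$ are the simple modules. Their
classes lie in $\Q\delta$ by \eqref{generic}. Only finitely many
polystable modules of dimension $r$ have given factors, which proves the
last claim.
\end{proof}

In place of a universal family we use a smooth projective variety $W$, a
generically finite surjection $f:W\to Y$, and a vector bundle $E$ of rank
$r$ on $W$ with an action of $f^*\B$. To find them, split $\B$ over a
finite extension of the function field and choose a $\B$--stable coherent
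lattice in the simple module. Then blow up until its pullback modulo
torsion is locally free. The $\B$--modules $E_w$ and $N_{f(w)}$ have the
same character, given by the reduced trace. So they have the same
composition factors.

\begin{lem}\label{blocks}
If $\Sigma_y\neq\Sigma_{y'}$, then $\Ext^*_\A(S,S')=0$ for all
$S\in\Sigma_y$ and $S'\in\Sigma_{y'}$.
\end{lem}

\begin{proof}
We first prove the vanishing under the assumption $S\notin\Sigma_{y'}$.
Let $x\in X$ be the support of $S$, and put $g=\pi f$. The perfect complex
$\mathcal T=R\sHom_\A(S,E)$ on $W$ has derived fibres $\RHom_\A(S,E_w)$.
It is exact outside $g^{-1}(x)$, so its determinant is $\cO(\Theta)$ for a
canonically defined divisor $\Theta$ supported on $g^{-1}(x)$. For a
smooth complete curve $C\to W$ we have
$$\Theta\cdot C=\chi(C,\mathcal T|_C)=\chi(S,Rg_*(E|_C))=0,$$
because $[S]\in\Q\delta$. By the negativity lemma \cite[3.39]{KM}, applied
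to the Stein factorization of $g$, we get $\Theta=0$.

Let $w$ lie over $y'$. By stability $\Hom(S,E_w)=\Hom(E_w,S)=0$, and so
$\Ext^3(S,E_w)=0$ as well. Near $w$ the complex $\mathcal T$ is therefore
given by a square matrix whose determinant is an equation for $\pm\Theta$.
Hence $\Ext^*(S,E_w)=0$.

If $M\subset E_w$ is a $\B$--submodule, stability gives
$\Hom(S,E_w/M)=0$, so $\Ext^1(S,M)=0$. The groups $\Hom(S,M)$ and
$\Ext^3(S,M)$ vanish as before, and $\chi(S,M)=0$. Thus $\Ext^*(S,M)=0$.
The same then holds for every composition factor of $E_w$.

It remains to show that distinct sets $\Sigma_y,\Sigma_{y'}$ are disjoint.
Otherwise we may assume that both $\Sigma_{y'}\cap\Sigma_y$ and
$\Sigma_{y'}\setminus\Sigma_y$ are nonempty. By the first part and Serre
duality there are no Ext groups between these two sets. So each
$\B_{y'}/\m_{y'}^k\B_{y'}$ splits canonically, as a left $\A$--module,
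into two nonzero summands.

The projections commute with right multiplication. In the limit they give
a nontrivial idempotent of the completion $\hat\B_{y'}$ which commutes
with $\A$. But $\hat\cO_{Y,y'}$ is a domain, and over its fraction field
$\A$ spans $\hat\B_{y'}$, which becomes a central simple algebra. This is
a contradiction.
\end{proof}

For the next two statements we replace $X$ by an affine open set, with
$A=\Gamma(X,\A)$, and $Y$ by its preimage. Write
$\M^\dagger=\sHom(\M,\omega_Y)$. Then $\B^{\dagger\dagger}$ is the
reflexive hull of $\B$. Since $X$ has canonical singularities, a generator
$\Omega$ of $\omega_X$ extends to a section of $\omega_Y$. The symmetric
form $\mathrm{Trd}(bb')\,\Omega$, where $\mathrm{Trd}$ is the reduced
trace, gives bimodule maps
$\B\to\B^{\dagger\dagger}\to\B^\dagger$.

\begin{lem}\label{split}
The composite $A\to R\Gamma(Y,\B)\to R\Gamma(Y,\B^\dagger)$ has a left
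inverse in the derived category of left $A$--modules, and also in that of
right $A$--modules.
\end{lem}

\begin{proof}
Let $\mathbb D$ be Grothendieck duality, normalized so that
$\mathbb D\B$ lies in degrees $\geq 0$. Its lowest cohomology sheaf is
$\B^\dagger$. We obtain maps
$$R\Gamma(Y,\B^\dagger)\to R\Gamma(Y,\mathbb D\B)=
\mathbb D\,R\Gamma(Y,\B)\to\mathbb DA\cong A.$$
The resulting endomorphism of $A$ is the identity over $X^\circ$, so it is
the identity.
\end{proof}

\begin{prop}\label{local}
For every simple $\B$--module $S$, the multiplication map
$\B\lt_AS\to S$ is an isomorphism. The map $\B\to\B^\dagger$ is an
isomorphism, $\B$ is maximal Cohen--Macaulay, and $R\Gamma(Y,\B)=A$.
\end{prop}

\begin{proof}
Fix $\Sigma=\Sigma_y$, and let $F$ be the finite set of points $y'$ with
$\Sigma_{y'}=\Sigma$. Each $S\in\Sigma$ is perfect over $A$. By Lemma
\ref{blocks} and passage to completions, $R\sHom_A(S,\M)$ is supported on
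$F$ for every coherent $\B$--module $\M$. The same holds for $\M'\lt_AS$,
if $\M'$ is a coherent right $\B$--module.

Consider the triangle
$$R\Gamma_F(\M)\to R\Gamma(Y,\M)\to R\Gamma(Y\setminus F,\M)$$
in $D(A)$. The cohomology modules of the first term are unions of finite
length modules with filtrations by members of $\Sigma$. So this term lies
in the localizing subcategory generated by $\Sigma$, while the third term
lies in its right orthogonal. Therefore
$R\Gamma_F(\M)=\Gamma_\Sigma R\Gamma(Y,\M)$, where $\Gamma_\Sigma$ is the
right adjoint to the inclusion of this subcategory.

Now let $\M$ be $\B$ or $\B^\dagger$. By Lemma \ref{split},
$R\Gamma(Y,\M)=A\oplus C$ for a complex $C$ which is exact over $X^\circ$.
Thus $C$ is annihilated by some nonzero function $\varphi$ on $X$, and
$$R\Gamma_F(\M)=J\oplus\Gamma_\Sigma C,\qquad J=\Gamma_\Sigma A.$$
The lowest nonzero cohomology module of $J$ contains some $S\in\Sigma$.
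Since $\RHom(S,J)=\RHom(S,A)$ lies in degree three by \eqref{locdual}, $J$
lies in degrees $\geq 3$. On the other hand $R\Gamma_F(\M)$ lies in
degrees $\leq 3$. The module $H^3_F(\M)$ is divisible by $\varphi$,
because $\M/\varphi\M$ has dimension two, and this forces
$H^3(\Gamma_\Sigma C)=0$. We conclude that
\begin{equation}\label{J}
J\cong H^3_F(\B)[-3]\cong H^3_F(\B^\dagger)[-3].
\end{equation}

By local duality, the dual of $H^3_F(\M)$ is the completion of
$\M^\dagger$ along $F$. So \eqref{J} shows that
$\B^{\dagger\dagger}\to\B^\dagger$ is an isomorphism near $F$. Together
with \eqref{locdual}, it also shows that $\B^{\dagger\dagger}\lt_AS$ lies
in degree zero and has the same dimension as $S$. The natural map
$S\to\B^{\dagger\dagger}\lt_AS$ is injective by Lemma \ref{split}, so it
is bijective.

It follows that $(\B^{\dagger\dagger}/\B)\otimes_AS=0$ for all
$S\in\Sigma$. By Nakayama's lemma $\B=\B^{\dagger\dagger}$ near $F$. The
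multiplication map $\B\lt_AS\to S$ is now a surjection between spaces of
the same dimension. This proves the first two assertions.

The same argument applies to right modules, and gives
$S^*\lt_A\B\cong S^*$. By adjunction and \eqref{locdual},
$$\RHom_\B(S,\B)=\RHom_A(S,R\Gamma(Y,\B))=S^*[-3]\lt_A\B=S^*[-3].$$
As this holds for all simple modules, $\B$ has depth three at every closed
point.

Finally take $\M=\B$. Since $\B$ is Cohen--Macaulay, \eqref{J} gives
$\Gamma_\Sigma C=0$ for every $\Sigma$. By Serre duality
$$\RHom_\B(\B\lt_AC,S)=\RHom_A(C,S)=0$$
for all simple $\B$--modules $S$, and so $\B\lt_AC=0$. By Lemma
\ref{split}, $C$ is a summand of $R\Gamma(Y,\B)\lt_AC=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mckay}, (a) and (b)]
At a codimension one point of $Y$, the form $\mathrm{Trd}(bb')\,\Omega$ is
a perfect pairing and $\mathrm{Trd}$ takes values in $\cO_Y$. So $\Omega$
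generates $\omega_Y$ there, and the discriminant of $\B$ is a unit. Hence
$\pi$ is crepant, $Y$ is a Calabi--Yau threefold, and $\B$ is Azumaya in
codimension one. Each simple module $S=\B\lt_\A S$ has projective
dimension at most three. Thus $\B$ is a crepant order.

Since $R\pi_*\B=\A$, the functor $\B\lt_\A-$ is fully faithful. If
$R\pi_*M=0$, then $\RHom_\B(S,M)=\RHom_\A(S,R\pi_*M)=0$ for all simple
$S$, and so $M=0$. This proves (a). Part (b) is Lemma \ref{simples}.
\end{proof}

For part (c) we need to know the modules supported on curves.

\begin{lem}\label{curves}
If $\zeta$ is the generic point of a curve $C\subset Y$, then $\B_\zeta$
has only one simple module.
\end{lem}

\begin{proof}
Extend the simple $\B_\zeta$--modules to coherent modules $M_1,\dots,M_k$
supported on $C$. Let $(M_i,M_j)$ be the alternating sum of the lengths of
their Ext groups over $\B_\zeta$. If $D$ is an ample divisor not
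containing $C$, then
$$(D\cdot C)\,(M_i,M_j)=\chi(M_i,M_j\lt\cO_D)=0,$$
since the second argument has class in $\Q\delta$ by (b).

The Grothendieck group of the completion $\hat\B_\zeta$ is free on the $k$
indecomposable projectives, and it is paired nondegenerately with the
simple modules. So all modules of finite length have class zero in it. The
class group of the Du Val singularity $\hat\cO_{Y,\zeta}$ is finite. By
Lemma \ref{easy}(b) the Grothendieck group has rank one, so $k=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mckay}(c)]
Let $F_1\subset K_0(\B)\otimes\Q$ be spanned by the modules with support
of dimension at most one. By (b) and Lemma \ref{curves}, its image in
$N(\B)$ is spanned by $\delta$ and the classes of $Rf_*(E|_C)$, for smooth
complete curves $C\to W$.

Let $\xi=[Q^+]-[Q^-]$, where $Q^\pm$ are locally projective and
$\chi(\xi,\delta)=0$. By (b), $\chi(\xi,S)=0$ for every simple module $S$.
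So $Q^+$ and $Q^-$ are locally isomorphic, and the first Chern class
$c_1(\xi)\in\Cl(Y)$ of the underlying sheaves is Cartier.

The same local isomorphisms trivialize the determinant of
$\sHom_\B(Q^+,E)-\sHom_\B(Q^-,E)$ on $W$. The transition functions are
reduced norms, whose $r$--th powers are the ordinary determinants. Hence
$$r\,\chi(\xi,Rf_*(E|_C))=\pm\,f^*c_1(\xi)\cdot C.$$
If $c_1(\xi)$ is torsion, it follows that $\xi$ is orthogonal to $F_1$.
Lemma \ref{easy}(b) shows that such a $\xi$ also lies in $F_1$.

These classes therefore span an isotropic subspace of $N(\B)$ of
codimension at most $1+\rk\Pic(Y)$. As $\chi$ is nondegenerate on
$N(\B)$, this codimension is at least $\frac12\dim N(\B)$.
\end{proof}

\begin{remark}
Suppose that $\alpha=0$. Then $\chi(\cO_\X,\delta)=1$, so (b) forces every
simple $\B$--module to have class $\delta$. Hence $\B$ is Azumaya and $Y$
is smooth, and we recover the McKay correspondence of \cite{BKR}.
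\end{remark}

\section{Deformations of Orders}

From now on $(Y_0,\B)$ denotes the result of applying Theorem \ref{mckay}
to the order of Proposition \ref{order}. Put $h=h^{2,1}$ and
$R=\C[[t_1,\dots,t_h]]$, with maximal ideal $\m$ and fraction field $K$.

The group $H^2(Y_0,\B)$ may obstruct deforming $\B$ as a sheaf of
algebras, so we allow the gluing to hold only up to inner automorphisms.
Choose a finite affine cover of $Y_0$, and let $V_I$ be the intersections
of its members. Let $\fu$ be the linear category with objects $I$, in
which $\Hom(I,J)$ is $\B(V_J)$ for $I\subset J$ and zero otherwise.

A deformation $\hat\fu$ of $\fu$ over $R$ consists of flat complete
$R$--algebras $B_I$ lifting $\B(V_I)$, and of bimodules
$\Hom(I,J)=B_Ju_{JI}$, with an associative composition. We write
$$u_{JI}\,b=\rho_{JI}(b)\,u_{JI},\qquad
u_{LJ}\,u_{JI}=c_{LJI}\,u_{LI}.$$
Here $\rho_{JI}:B_I\to B_J$ lifts the restriction map, and
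$c_{LJI}\in 1+\m B_L$ satisfies a cocycle condition.

\begin{prop}\label{versal}
There is a deformation $\hat\fu$ over $R$ to which no nonzero derivation
$\sum a_i\,\partial/\partial t_i$ of $R$ extends.
\end{prop}

\begin{proof}
The Hochschild complex of $\fu$ is quasi--isomorphic, as a dg Lie algebra,
to that of $D^b(\B)$. This is proved in \cite[\S 7]{LV} for the structure
sheaf, and the proof is the same for a quasi--coherent sheaf of algebras.
Indeed, restriction to the cover embeds $D^b(\B)$ in the derived category
of $\fu$, which gives a morphism of dg Lie algebras by \cite{Ke}. Both
complexes compute the Ext groups of the diagonal bimodule $\B$.

For a smooth proper Calabi--Yau category in characteristic zero, this dg
Lie algebra is homotopy abelian \cite{KKP}, \cite{Iw}. Hence there is a
Maurer--Cartan element $\gamma=\sum t_i\kappa_i+\cdots$ over $R$, where
the $\kappa_i$ represent a basis of $HH^2(\B)$. It defines $\hat\fu$.

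A derivation $\partial$ extends to $\hat\fu$ exactly when $\partial\gamma$
is a coboundary in the Hochschild complex of $\hat\fu$ over $R$. This
complex has a minimal model with underlying module $R\otimes HH^*(\B)$.
Since $HH^1(\B)=0$, its second cohomology is a submodule of
$R\otimes HH^2(\B)$. The classes of the $\partial\gamma/\partial t_i$
reduce to the $\kappa_i$, so they are independent over $R$.
\end{proof}

\begin{prop}\label{centre}
The centre $O_I$ of $B_I$ is a flat deformation of $\cO(V_I)$, and
$\rho_{JI}(O_I)\subset O_J$.
\end{prop}

\begin{proof}
We argue by induction along small extensions $R'\to R''=R'/\C\epsilon$ of
Artinian quotients of $R$. Assume the statement over $R''$. Let $z$ be
central over $R''$, and choose a lift $\tilde z$ over $R'$. Then
$[\tilde z,b]=\epsilon\,d_z(b)$ for a derivation $d_z$ of $\B(V_I)$.

The restriction of $d_z$ to the centre $\cO(V_I)$ depends only on the
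reduction of $z$ modulo $\m$. We obtain a skew biderivation of $\cO(V_I)$.
These are compatible with restriction, and so they define a bivector field
on $Y_0$. Contracting it with the volume form gives a $1$--form over the
locus of $X$ with trivial isotropy. This form extends to $\X$, where
$H^0(\X,\Omega^1)=0$. So the bivector field vanishes.

Thus $d_z$ is $\cO(V_I)$--linear, and it is inner by Lemma \ref{easy}(a).
After changing $\tilde z$ by a multiple of $\epsilon$ we may assume that
it is central. The centre over $R'$ therefore surjects onto the centre
over $R''$, with kernel $\epsilon\,\cO(V_I)$, and so it is flat. If
$\tilde z$ is central, the derivation of $\B(V_J)$ attached to
$\rho_{JI}(\tilde z)$ vanishes on $\B(V_I)$ and hence vanishes. This
completes the induction.
\end{proof}

The rings $O_I$ glue to a flat formal deformation $\hat\fY$ of $Y_0$.
Since $H^1$ and $H^2$ of $\cO_{Y_0}$ vanish, line bundles lift uniquely to
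$\hat\fY$. By Grothendieck's existence theorem, $\hat\fY$ is the
completion of a flat projective scheme $\fY$ over $R$, and
$\Pic(\fY)=\Pic(Y_0)$. Rational Gorenstein singularities are an open
condition in flat families \cite{El}, and $\omega_{\fY/R}$ is trivial. So
the fibres of $\fY$ are Calabi--Yau threefolds. We write $Y$ for the
generic fibre.

We record some properties of this family. The morphisms
$\Spec O_I\to\fY$ are regular, because $\fY$ is excellent and they induce
isomorphisms on completions at closed points. They form a faithfully flat
cover, because every closed point of $\fY$ lies on $Y_0$. The rings $O_I$
are normal domains. The algebra $B_I$ is finite and maximal
Cohen--Macaulay over $O_I$, and $B_J=B_I\otimes_{O_I}O_J$. It has finite
global dimension, since the $t_i$ form a regular central sequence in its
radical.

The non--Azumaya loci of the $B_I$ are defined by Fitting ideals, which
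commute with flat base change. They therefore algebraize to a closed
subscheme of $\fY$. Let $\fZ$ be its union with the locus where $\fY$ is
not smooth over $R$. The special fibre of $\fZ$ has dimension at most one,
and hence so do all its fibres. Put $\fU=\fY\setminus\fZ$. Let $\fU_I$ be
its preimage in $\Spec O_I$, and let $U$ be its generic fibre.

\begin{prop}\label{KS}
The Kodaira--Spencer map
$\bigoplus_iK\,\partial/\partial t_i\to H^1(U,T_U)$ is injective.
\end{prop}

\begin{proof}
Suppose that $\partial$ is in the kernel. Then it lifts to a derivation of
$\cO_U$, and by normality to one of $\cO_Y$. After clearing denominators
it lifts to $\fY$, and so compatibly to the $O_I$. We will extend it to
$\hat\fu$, so that $\partial=0$ by Proposition \ref{versal}.

Let $B_I^0$ be the trace zero part of $B_I$. Over $\fU_I$, the extensions
of $\partial$ to the Azumaya algebra $B_I$ form a torsor under $B^0_I$.
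Its class lies in $H^1(\fU_I,B^0_I)=H^2_\fZ(B^0_I)$. As $B^0_I$ is maximal
Cohen--Macaulay, this class vanishes if it does so at every prime of
height two lying over $\fZ$. Since $\fZ$ has codimension at least two in
each fibre, such a prime lies over a codimension two point of $Y$.

The vanishing can be checked over the completed strict henselization $O$
at this prime, to which $\partial$ extends. Here $O=T^\Gamma$, where
$T=k[[u,v]]$ and the finite group $\Gamma$ acts freely on the punctured
spectrum. By normality $\partial$ extends $\Gamma$--equivariantly to $T$.
The reflexive hull of $B_I\otimes T$ is free and Azumaya in codimension
one, so it is Azumaya and hence a matrix algebra over $T$. Extend
$\partial$ to it entry by entry, average over $\Gamma$, and restrict to
the invariants, which are $B_I\otimes O$. This trivializes the torsor.

So $\partial$ extends to a derivation $\partial_I$ of each $B_I$. The
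difference $\partial_J\rho_{JI}-\rho_{JI}\partial_I$ is $O_I$--linear, so
by Lemma \ref{easy}(a) it is the commutator with some $a_{JI}\in B_J$.
Setting $\partial u_{JI}=a_{JI}u_{JI}$ extends $\partial$ to the bimodules
$\Hom(I,J)$. The failure of the Leibniz rule on the products
$u_{LJ}u_{JI}$ is a \v{C}ech $2$--cocycle with values in the centre. Since
$H^2(\hat\fY,\cO)=0$, we can remove it by adding central elements to the
$a_{JI}$.
\end{proof}

\section{Algebraization of the Deformed Category}

A coherent $\hat\fu$--module will mean a family of finite $B_I$--modules
$M_I$ with isomorphisms $\Hom(I,J)\otimes_{B_I}M_I\cong M_J$, compatible
with composition. The $B_I$ themselves need not form one. In order to pass
to the generic fibre we first show that there are enough such modules.

\begin{lem}\label{fullsupport}
There is a coherent $\hat\fu$--module $\N$ such that each $\N_I$ is
locally projective of positive rank over $\fU_I$.
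\end{lem}

\begin{proof}
The reduced norms of the $c_{LJI}$ form a $2$--cocycle with values in
$1+\m\cO_{\hat\fY}$. This sheaf is uniquely divisible, and its second
cohomology vanishes because $H^2(Y_0,\cO)=0$. After rescaling the $u_{JI}$
by central units, we may assume that the $c_{LJI}$ have reduced norm one.

Let $\G_I$ be the $\mu_r$--gerbe over $\fU_I$ which classifies vector
bundles $E_I$ with isomorphisms $\sEnd(E_I)\cong B_I$ and
$\det E_I\cong\cO$. The $\rho_{JI}$ give equivalences between the
restrictions of these gerbes. The $c_{LJI}$, having norm one, make these
equivalences into a descent datum.

We claim that this datum is effective. It suffices to show that in \'etale
cohomology
\begin{equation}\label{descent}
R\Gamma(\fU,\mu_r)=\operatorname*{holim}_I R\Gamma(\fU_I,\mu_r).
\end{equation}
Let $j:\fU\to\fY$ be the inclusion and $\mathcal F=Rj_*\mu_r$. By proper
base change, the left side is $R\Gamma(Y_0,\mathcal F|_{Y_0})$. The
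formation of $\mathcal F$ commutes with the regular morphisms
$\Spec O_I\to\fY$, by Popescu's theorem and smooth base change. Gabber's
affine analogue of proper base change \cite{Ga} then gives
$R\Gamma(\fU_I,\mu_r)=R\Gamma(V_I,\mathcal F|_{V_I})$. Now \eqref{descent}
is Zariski descent on $Y_0$.

We obtain a $\mu_r$--gerbe on $\fU$ which restricts compatibly to the
$\G_I$. As $\fU$ has an ample line bundle, this gerbe carries a twisted
vector bundle $P$ of positive rank \cite{dJ}. Put
$\N_I=\Gamma(\fU_I,\sHom(P,E_I))$. This is finite over $O_I$, since $O_I$
is normal and the complement of $\fU_I$ has codimension at least two. Its
formation commutes with the flat maps $O_I\to O_J$.
\end{proof}

\begin{lem}\label{generator}
There is a coherent $\hat\fu$--module $G$, having $\N$ as a summand, such
that $G_I$ is a compact generator of $D(B_I)$ for every $I$.
\end{lem}

\begin{proof}
Let $\mathfrak z$ be the ideal of $\fZ$ and put
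$\bar B_I=B_I/\mathfrak zB_I$. The obstructions to trivializing the
cocycle $c$ in the $\bar B_I$, order by order in $\m$, lie in the second
cohomology of coherent sheaves on $\fZ\cap Y_0$. They vanish for dimension
reasons. So the $\bar B_I$ form a coherent $\hat\fu$--module $\bar B$, and
we put $G=\N\oplus\bar B$.

The module $G_I$ is compact, since $B_I$ has finite global dimension. The
localizing subcategory generated by $\bar B_I$ contains every complex
supported on $\fZ$. A complex orthogonal to $\bar B_I$ is therefore a
direct image from $\fU_I$. This scheme is quasi--affine and $\N_I$ is a
local progenerator on it, so a complex which is also orthogonal to $\N_I$
is zero.
\end{proof}

Choose a resolution $q:\tilde Y\to Y$ over $K$ as in Lemma \ref{IH}. We
take it to be the generic fibre of a projective morphism
$q:\tilde\fY\to\fY$ which is an isomorphism over $\fU$.

\begin{prop}\label{category}
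Over an algebraic closure $\bar K$ there is a smooth proper dg category
$\CC$ with $\dim HH_i(\CC)\leq\dim HH_i(\B)$ for all $i$, and a dg functor
$\Psi:D^b(\tilde Y_{\bar K})\to\CC$, such that for closed points $a,b$
\begin{enumerate}
\item[(a)] $\RHom(\Psi\cO_a,\Psi\cO_b)=0$ if $q(a)\neq q(b)$;
\item[(b)] $\chi(\Psi\cO_{\tilde Y},\Psi\cO_a)\neq0$ if $a$ lies in $U$.
\end{enumerate}
\end{prop}

\begin{proof}
We use the derived form of Grothendieck's existence theorem
\cite[\S 8.5]{Lu}: for a proper $R$--scheme, completion is a symmetric
monoidal equivalence on bounded above complexes with coherent cohomology.
The dg algebras $\RHom_{B_I}(G_I,G_I)$ glue on $\hat\fY$. So they come
from a sheaf of dg algebras $\DD$ on $\fY$ with bounded coherent
cohomology. By Lemma \ref{generator}, its pullback to $O_I$ is Morita
equivalent to $B_I$.

Let $\CC_R$ be the category of perfect $\DD$--modules. It is proper over
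the regular ring $R$, and its special fibre is Morita equivalent to
$D^b(\B)$. To see that it is smooth, we must show that the diagonal
bimodule is perfect on $\fY\times_R\fY$. This can be checked on the
faithfully flat cover by the rings $O_I\hat\otimes_RO_J$. There
$\DD\boxtimes\DD^{op}$ is Morita equivalent to
$B_I\hat\otimes_RB_J^{op}$, which has finite global dimension, so every
module with bounded coherent cohomology is perfect.

The Hochschild homology of $\CC_R$ is therefore a perfect complex of
$R$--modules, compatible with base change. Let
$\CC=\CC_R\otimes_R\bar K$. The inequality follows by semicontinuity.

Let $q^*\N_I$ be the underived pullback. The complexes
$R\sHom_{B_I}(G_I,q^*\N_I)$ have bounded coherent cohomology, and they
glue on the completion of $\tilde\fY$. They algebraize to a complex
$\mathcal K$ on $\tilde\fY$ with an action of $\DD$. On the generic fibre,
where $\tilde Y$ is smooth, define $\Psi(M)=Rq_*(\mathcal K\lt M)$. This
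has bounded coherent cohomology, so it is perfect, as $\CC$ is smooth.

The object $\Psi\cO_a$ is supported at $q(a)$, which gives (a). Over
$\fU$, the module $\mathcal K$ is the summand of $\DD$ defined by $\N$.
Its derived endomorphism algebra there is a vector bundle of positive
rank, placed in degree zero. For $a\in U$ the complex
$\RHom(\Psi\cO_{\tilde Y},\Psi\cO_a)$ is the fibre of this bundle at $a$,
which gives (b).
\end{proof}

\section{Twisted Cohomology as Intersection Cohomology}

We now compute the intersection cohomology of the generic fibre. We extend
scalars to $\bar K$ and choose an isomorphism of fields $\bar K\cong\C$,
so that $Y$ becomes a complex Calabi--Yau threefold. By Lemma \ref{IH},
its intersection Hodge numbers do not depend on this choice.

\begin{prop}\label{lower}
We have $\rk\Pic(Y)\geq h^{1,1}$ and $\dim IH^{2,1}(Y)\geq h^{2,1}$.
\end{prop}

\begin{proof}
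A line bundle on $\fY$ which is trivial on $Y$ is trivial on $Y_0$, since
by semicontinuity both it and its inverse have a nonzero section there. So
$\rk\Pic(Y)\geq\rk\Pic(Y_0)$. This is at least $h^{1,1}$, by Theorem
\ref{mckay}(c) and Proposition \ref{order}.

Each $\partial/\partial t_i$ has a Kodaira--Spencer class for the pair
$(\tilde Y,D)$, which lies in $H^1(\tilde Y,T(-\log D))$. The volume form
of $Y$ is a section of $\Omega^3_{\tilde Y}=\Omega^3(\log D)(-D)$.
Contracting with it gives $h$ classes in
$H^1(\tilde Y,\Omega^2(\log D)(-D))$. By Proposition \ref{KS}, their
images in $H^1(U,\Omega^2)\cong H^1(U,T_U)$ are linearly independent. The
restriction to $U$ factors through $H^1(\tilde Y,\Omega^2(\log D))$, so
Lemma \ref{IH}(b) gives the second inequality.
\end{proof}

\begin{prop}\label{upper}
We have $\dim IH^2(Y)\leq h^{1,1}$ and $\dim IH^{2,1}(Y)\leq h^{2,1}$.
\end{prop}

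\begin{proof}
Let $\CC$ and $\Psi$ be as in Proposition \ref{category}. Since both
categories are smooth and proper, $\Psi$ has a right adjoint $\Phi$, and
$\Phi\Psi$ is given by a perfect kernel on $\tilde Y\times\tilde Y$
\cite{T2}. By property (a), this kernel is supported on the union of the
diagonal and $D\times D$. Its class in $K$--theory is therefore the sum of
a class supported on the diagonal and a class supported on $D\times D$.

The endomorphism of $HH_*(\tilde Y)\cong H^*(\tilde Y)$ induced by
$\Phi\Psi$ is the cohomological transform of the kernel \cite{MS}. Let
$H_c\subset H^*(\tilde Y)$ be the image of $H^*_c(U)$, that is, the ideal
of classes which vanish on $D$. The part of the kernel supported on
$D\times D$ acts as zero on $H_c$. The other part acts as multiplication
by a class $\gamma\in H^{even}(\tilde Y)$. The component of $\gamma$ in
degree zero is the number in property (b), so $\gamma$ is invertible.
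Hence
$$\Psi_*:H_c\longrightarrow HH_*(\CC)$$
is injective. By Lemma \ref{IH}(b), $IH^3(Y)$ is a quotient Hodge
structure of $H^3_c$. This gives
$$\dim IH^{2,1}(Y)\leq\dim HH_1(\CC)\leq\dim HH_1(\B)=h^{2,1}.$$

Let $\Lambda=H_c\cap(H^4\oplus H^6)$. It consists of algebraic classes.
The map $H^4_c(U)\to H^4(\tilde Y)$ is dual to the surjection
$H^2(\tilde Y)\to H^2(U)$, so $\dim\Lambda=1+\dim IH^2(Y)$. The Mukai
pairing on $HH_0(\CC)$ is nondegenerate and computes the Euler form
\cite{Sh}. For $x,y\in\Lambda$, adjunction gives
$$\langle\Psi_*x,\Psi_*y\rangle=\langle x,\gamma y\rangle=0$$
for degree reasons. So $\Psi_*\Lambda$ is isotropic, and
$$2+2\dim IH^2(Y)\leq\dim HH_0(\CC)\leq\dim HH_0(\B)=2+2h^{1,1}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Propositions \ref{lower} and \ref{upper} and Lemma \ref{IH}(a),
$$\rk\Pic(Y)=\rk\Cl(Y)=\dim IH^{1,1}(Y)=h^{1,1},\qquad
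\dim IH^{2,1}(Y)=h^{2,1}.$$

The family $\fY$, with generators of its Picard group, descends to a flat
projective family over a finitely generated $\C$--subalgebra $R_1$ of $R$.
The fibre over the image $0$ of the closed point is $Y_0$. Over a dense
open subset of $\Spec R_1$ the pair $(\tilde Y,D)$ spreads out, and the
Hodge numbers in Lemma \ref{IH} are constant. After shrinking this subset,
the chosen line bundles also span a group of rank $h^{1,1}$ on each fibre.
These fibres are $\Q$--factorial and have the required intersection Hodge
numbers.

Pull the family back to a smooth curve which passes through $0$ and meets
this open set. After deleting finitely many points of the curve we obtain
the family $Y_t$.

Finally, let $L$ be ample on $X$. The bundle $\pi^*L$ extends to a line
bundle $\mathcal L$ on the family. We have
$H^i(Y_0,\pi^*L^k)=H^i(X,L^k)=0$ for $i,k>0$, so near $0$ the sections of
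all powers of $\pi^*L$ extend. The relative Proj of the section ring of
$\mathcal L$ is then a flat family $X_t$ with $X_0=X$. After shrinking the
curve again, the $X_t$ are Calabi--Yau threefolds and the morphisms
$Y_t\to X_t$ are birational. They are crepant, because both canonical
classes are trivial.
\end{proof}

Combining the theorem with the twisted Chern character of \cite{AR},
\cite{TX}, we obtain a geometric description of twisted $K$--theory.

\begin{cor}
For $t\neq0$ there is an isomorphism of $\Z/2$--graded vector spaces
$${}^\alpha K^*_{orb}(\X)\otimes\C\cong IH^*(Y_t,\C).$$
If $Y_t$ has a small analytic resolution $Y'$, for instance if its
singularities are nodes, then both sides are isomorphic to $H^*(Y',\C)$.
\end{cor}

\begin{example}
Let $E$ be the elliptic curve with an automorphism of order three. Let
$G\cong(\Z/3)^2$ be the group of diagonal matrices in $SL_3(\C)$ whose
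entries are cube roots of unity, and put $\X=[E^3/G]$. The untwisted
sector has $h^{1,1}=3$ and $h^{2,1}=0$.

Take a nonzero $\alpha\in H^2(G,U(1))$. For $g\neq1$, the group $G$ acts
on $L_\alpha$ over the sector of $g$ by a nontrivial character of
$G/\langle g\rangle$, and $g^{-1}$ gives the inverse character. The two
scalar elements fix isolated points, which are fixed by all of $G$, so
they contribute nothing. The other six elements form three inverse pairs,
and each fixes nine $G$--stable copies of $E$. On each copy $H^0$ and
$H^2$ are projected out, while $H^{1,0}$ survives for exactly one member
of the pair. Hence $(h^{1,1},h^{2,1})=(3,27)$.

Since $X$ is $\Q$--factorial of Picard number three, no divisor is
extracted and $Y_0=X$. So $E^3/G$ deforms, with $27$ effective parameters,
to $\Q$--factorial Calabi--Yau threefolds with intersection Hodge numbers
$(3,27)$.
\end{example}

\begin{thebibliography}{CGW}

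\bibitem[AP]{AP} A.~Adem and J.~Pan, \emph{Toroidal orbifolds, gerbes and
group cohomology}, Trans. Amer. Math. Soc. 358 (2006).

\bibitem[AR]{AR} A.~Adem and Y.~Ruan, \emph{Twisted orbifold $K$--theory},
Comm. Math. Phys. 237 (2003).

\bibitem[ARZ]{ARZ} A.~Adem, Y.~Ruan and B.~Zhang, \emph{A stringy product
on twisted orbifold $K$--theory}, arXiv:math/0605534.

\bibitem[AM]{AM} P.~Aspinwall and D.~Morrison, \emph{Stable singularities
in string theory}, with an appendix by M.~Gross, Comm. Math. Phys. 178
(1996).

\bibitem[Ba]{Ba} V.~Baranovsky, \emph{Orbifold cohomology as periodic
cyclic homology}, Internat. J. Math. 14 (2003).

\bibitem[BL]{BL} D.~Berenstein and R.~Leigh, \emph{Non-commutative
Calabi--Yau manifolds}, Phys. Lett. B 499 (2001).

\bibitem[BT]{BT} P.~Boyle Smith and Y.~Tachikawa, \emph{On generalised
discrete torsion}, arXiv:2604.01225.

\bibitem[BKR]{BKR} T.~Bridgeland, A.~King and M.~Reid, \emph{The McKay
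correspondence as an equivalence of derived categories}, J. Amer. Math.
Soc. 14 (2001).

\bibitem[CGW]{CGW} A.~C\u{a}ld\u{a}raru, A.~Giaquinto and S.~Witherspoon,
\emph{Algebraic deformations arising from orbifolds with discrete
torsion}, J. Pure Appl. Algebra 187 (2004).

\bibitem[dJ]{dJ} A.~J.~de Jong, \emph{A result of Gabber}, preprint.

\bibitem[DF]{DF} M.~Douglas and B.~Fiol, \emph{D-branes and discrete
torsion II}, arXiv:hep-th/9903031.

\bibitem[El]{El} R.~Elkik, \emph{Singularit\'es rationnelles et
d\'eformations}, Invent. Math. 47 (1978).

\bibitem[Ga]{Ga} O.~Gabber, \emph{Affine analog of the proper base change
theorem}, Israel J. Math. 87 (1994).

\bibitem[HLP]{HLP} D.~Halpern-Leistner and D.~Pomerleano,
\emph{Equivariant Hodge theory and noncommutative geometry}, Geom. Topol.
24 (2020).

\bibitem[Iw]{Iw} I.~Iwanari, \emph{Period mappings for noncommutative
algebras}, Adv. Math. 352 (2019).

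\bibitem[J]{J} D.~Joyce, \emph{On the topology of desingularizations of
Calabi--Yau orbifolds}, arXiv:math/9806146.

\bibitem[KKP]{KKP} L.~Katzarkov, M.~Kontsevich and T.~Pantev, \emph{Hodge
theoretic aspects of mirror symmetry}, Proc. Sympos. Pure Math. 78 (2008).

\bibitem[Ke]{Ke} B.~Keller, \emph{Derived invariance of higher structures
on the Hochschild complex}, preprint (2003).

\bibitem[Ki]{Ki} A.~King, \emph{Moduli of representations of finite
dimensional algebras}, Quart. J. Math. 45 (1994).

\bibitem[KM]{KM} J.~Koll\'ar and S.~Mori, \emph{Birational Geometry of
Algebraic Varieties}, Cambridge University Press, 1998.

\bibitem[Kr]{Kr} A.~Kresch, \emph{On the geometry of Deligne--Mumford
stacks}, Proc. Sympos. Pure Math. 80 (2009).

\bibitem[LV]{LV} W.~Lowen and M.~Van den Bergh, \emph{Hochschild
cohomology of abelian categories and ringed spaces}, Adv. Math. 198
(2005).

\bibitem[Lu]{Lu} J.~Lurie, \emph{Spectral Algebraic Geometry}, book
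manuscript (2018).

\bibitem[MS]{MS} E.~Macr\`{\i} and P.~Stellari, \emph{Infinitesimal
derived Torelli theorem for K3 surfaces}, Int. Math. Res. Not. (2009).

\bibitem[PRY]{PRY} J.~Pan, Y.~Ruan and X.~Yin, \emph{Gerbes and twisted
orbifold quantum cohomology}, Sci. China Ser. A 51 (2008).

\bibitem[R1]{R1} Y.~Ruan, \emph{Discrete torsion and twisted orbifold
cohomology}, arXiv:math/0005299.

\bibitem[R2]{R2} Y.~Ruan, \emph{Stringy geometry and topology of
orbifolds}, arXiv:math/0011149.

\bibitem[Sh]{Sh} D.~Shklyarov, \emph{Hirzebruch--Riemann--Roch-type
formula for DG algebras}, Proc. London Math. Soc. 106 (2013).

\bibitem[T1]{T1} B.~To\"en, \emph{Th\'eor\`emes de Riemann--Roch pour les
champs de Deligne--Mumford}, $K$--Theory 18 (1999).

\bibitem[T2]{T2} B.~To\"en, \emph{The homotopy theory of dg-categories and
derived Morita theory}, Invent. Math. 167 (2007).

\bibitem[TX]{TX} J.-L.~Tu and P.~Xu, \emph{Chern character for twisted
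$K$--theory of orbifolds}, Adv. Math. 207 (2006).

\bibitem[V]{V} C.~Vafa, \emph{Modular invariance and discrete torsion on
orbifolds}, Nucl. Phys. B 273 (1986).

\bibitem[VW]{VW} C.~Vafa and E.~Witten, \emph{On orbifolds with discrete
torsion}, J. Geom. Phys. 15 (1995).

\bibitem[VdB]{VdB} M.~Van den Bergh, \emph{Non-commutative crepant
resolutions}, in: The Legacy of Niels Henrik Abel, Springer, 2004.

\bibitem[Y]{Y} T.~Yasuda, \emph{Twisted jets, motivic measures and
orbifold cohomology}, Compos. Math. 140 (2004).

\end{thebibliography}

\end{document}
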